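\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}
\usepackage{geometry}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Heis{\mathbb{H}}
\def\Nil{\operatorname{Nil}}
\def\Hom{\operatorname{Hom}}
\def\epi{\operatorname{Epi}}
\def\aut{\operatorname{Aut}}
\def\corank{\operatorname{corank}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{Free quotients of hyperbolic $3$-manifold groups: universality and undecidability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We show that every finitely presented group $G$ is a quotient of the fundamental group of a closed hyperbolic $3$-manifold $M$ in such a way that every homomorphism from $\pi_1(M)$ to a free group, to a right-angled Artin group, or to one prescribed torsion-free hyperbolic group factors through $G$. The image of $[M]$ in $H_3(G)$ can be prescribed, and $M$ can be constructed by an algorithm. Thus the classification of systems of hypersurfaces in hyperbolic $3$-manifolds contains the solution of arbitrary systems of coefficient-free equations in a free group. We deduce that no algorithm decides whether the group of a closed hyperbolic $3$-manifold maps onto $F_2\times F_2$, and that none decides whether the manifold has a degree one map onto the Heisenberg nilmanifold. We also determine the sets of mapping degrees between hyperbolic $3$-manifolds.
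\end{abstract}

\section{Introduction}

Epimorphisms from the fundamental group of a closed manifold $M$ onto the free group $F_r$ have a geometric meaning. Marzantowicz and Michalak \cite{MM} proved that they correspond bijectively to framed cobordism classes of systems of $r$ disjoint connected two-sided hypersurfaces with connected complement, and that each of them comes from the Reeb graph of a Morse function. For surfaces they recovered in this way the classification of Grigorchuk, Kurchanov and Zieschang \cite{GKZ}, and in their closing section they raise the problem of describing these cobordism sets for other manifolds, hyperbolic ones in particular. In dimension at least four every finitely presented group $G$ is a fundamental group, so this is the general problem of describing $\Hom(G,F_r)$. The groups of $3$-manifolds are very special, and one might expect duality and geometry to restrict the answer. Which of the sets $\Hom(G,F_r)$ occur for closed hyperbolic $3$-manifolds? We show that all of them do.

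Our main result is Theorem \ref{thm:main}, read together with Propositions \ref{prop:raag} and \ref{prop:hyp}. Let $G$ be a finitely presented group, let $\xi\in H_3(G;\Z)$, and let $\Gamma$ be a torsion-free hyperbolic group. Then there are a closed oriented hyperbolic $3$-manifold $M$ and an epimorphism $e\colon\pi_1(M)\to G$ such that $e_*[M]=\xi$ and
$$
e^*\colon \Hom(G,\Lambda)\longrightarrow \Hom(\pi_1(M),\Lambda)
$$
is a bijection whenever $\Lambda$ is a free group, a right-angled Artin group or $\Gamma$. It follows that $\pi_1(M)$ has the same free quotients and the same limit quotients as $G$, and that every finitely generated residually free group is the largest residually free quotient of a closed hyperbolic $3$-manifold group (Corollary \ref{cor:systems}). Prescribing $\xi$ lets us determine which sets of integers are the degrees of all maps from a closed hyperbolic $3$-manifold to a given one (Corollary \ref{cor:degrees}).

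The construction is effective, and this produces unsolvable problems in a subject known for its algorithms \cite{AFW,Lackenby}. The Poincar\'e conjecture can be stated as the uniqueness, up to equivalence, of an epimorphism from the genus $g$ surface group onto $F_g\times F_g$ (see \cite[Theorem 3.3]{MM}). One dimension higher even existence cannot be decided. By Theorem \ref{thm:product}, for each $r\geq 2$ no algorithm tells whether the group of a closed hyperbolic $3$-manifold maps onto $F_r\times F_r$. In contrast, the existence of an epimorphism onto $F_r$ is decidable \cite{Razborov}, even in polynomial space \cite{PSPACE}. The second problem concerns only $3$-manifolds and maps between them. By Theorem \ref{thm:degree}, no algorithm tells whether a closed hyperbolic $3$-manifold admits a degree one map onto the Heisenberg nilmanifold.

Earlier work on free quotients of $3$-manifold groups concentrated on the corank, the largest rank of a free quotient. Harvey \cite{Harvey}, Leininger and Reid \cite{LR} and Sikora \cite{Sikora} disproved a conjectured lower bound for it in terms of the first Betti number, and Harvey found hyperbolic manifolds of corank one with any positive $b_1$. This existence statement is the case $G=\Z^k$ of our theorem. Kapovich and Millson \cite{KM} proved a universality theorem for $\mathrm{SL}(2)$-representation schemes of $3$-manifold groups. It describes open pieces of these schemes, whereas here the targets are discrete and all homomorphisms are controlled. If one asks only for a hyperbolic group in place of $\pi_1(M)$, then the factorization for free targets follows from Rips constructions with Kazhdan kernel \cite{BO}, a method not available for $3$-manifolds. For general finitely presented domains the epimorphism problem is known to be undecidable for nilpotent targets (Remeslennikov \cite{Rem}, see \cite{ESW}) and for products of hyperbolic groups (Tsouvalas \cite{Tsouvalas}). We know of no earlier result of this kind with $3$-manifold groups as domains. Finite sets of mapping degrees were realized by Costoya, Mu\~noz and Viruel \cite{CMV}, answering a question of Neofytidis, Wang and Wang \cite{NWW}. In Corollary \ref{cor:degrees} both manifolds are hyperbolic and the target is given in advance.

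The difficulty is that one cannot simply add a relation to a $3$-manifold group, since Dehn surgery also adds a generator. Instead we cut out a genus two handlebody and glue in a homology handlebody all of whose homomorphisms to the target are abelian. The target then sees exactly one new relation, namely that two chosen elements commute, and such relations turn out to be enough. The ingredients are classical. Homology handlebodies of corank one go back to Jaco and McMillan (see \cite{McMillan}), ours is built on the Lyndon--Sch\"utzenberger equation \cite{LS}, and hyperbolicity comes from theorems of Myers \cite{Myers} and Thurston \cite{Thurston}. The two reductions rest on Mihailova's fibre product \cite{Mihailova} and on Hilbert's tenth problem \cite{Mat}.

Section \ref{sec:gadget} constructs the homology handlebodies. Section \ref{sec:real} contains the realization theorem and its consequences for systems of hypersurfaces and for mapping degrees. The undecidability results are proved in Section \ref{sec:undec}.

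\section{Homology handlebodies with only abelian representations}\label{sec:gadget}

All manifolds are compact and orientable, and connected unless we say otherwise. Homology has integer coefficients, $BG$ is a $K(G,1)$-space, and $f_\#$ is the homomorphism induced by a map $f$ on fundamental groups. Basepoints are suppressed.

We use the following property of a torsion-free hyperbolic group, and so of a free group: the centralizer of a nontrivial element is infinite cyclic and malnormal. Hence commutation is transitive on nontrivial elements, and if $g\neq 1$ commutes with $hgh^{-1}$, then $g$ commutes with $h$.

\subsection{Admissible groups}

\begin{definition}
Let $n\geq 2$. A group $\Lambda$ is \emph{$n$-admissible} if
\begin{enumerate}[({A}1)]
\item any $x,y,z\in\Lambda$ with $x^ny^nz^{n+1}=1$ generate an abelian subgroup;
\item for every finitely generated $S\leq\Lambda$ and every nontrivial central element $c\in S$ there is a homomorphism $S\to\R$ which does not vanish on $c$.
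\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:raag}
Free groups and right-angled Artin groups are $n$-admissible for all $n\geq 2$.
\end{proposition}

\begin{proof}
For free groups (A1) is the theorem of Lyndon and Sch\"utzenberger \cite{LS}. A non-abelian subgroup of a right-angled Artin group maps onto $F_2$ \cite{AM}, so (A1) follows for these groups too.

The groups in question act freely and by semisimple isometries on CAT(0) cube complexes. The minimal set of $c$ splits as $Z\times\R$, where the $\R$-lines are the axes of $c$. The centralizer of $c$ preserves this splitting and acts on the factor $\R$ by translations \cite[II.6.8]{BH}. This action is the homomorphism required in (A2).
\end{proof}

Now let $\Gamma$ be a torsion-free hyperbolic group with Cayley graph $X$. For $g\neq1$ let $\ell(g)$ be the stable translation length, and let $L_g\colon\R\to X$ be any geodesic line from the repelling to the attracting fixed point of $g$. There are constants $\varepsilon,\kappa>0$, depending only on $X$, with the following standard properties (see \cite{BH,CDP}):
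\begin{enumerate}[(a)]
\item $\ell(g)\geq\varepsilon$ and $\ell(g^k)=|k|\,\ell(g)$;
\item $d\bigl(g^kL_g(t),L_g(t+k\ell(g))\bigr)\leq\kappa$ for all $k\in\Z$ and $t\in\R$;
\item if $\ell(g)\geq\kappa$, then $|d(o,go)-\ell(g)-2d(o,L_g)|\leq\kappa$ for all $o\in X$.
\end{enumerate}

\begin{lemma}\label{lem:period}
For every $R$ there is $K$ with the following property. If $g,h\neq 1$ and, for some arc-length parametrizations, $d(L_g(t),L_h(t))\leq R$ on an interval of length $K\max(\ell(g),\ell(h))$, then $g$ and $h$ commute.
\end{lemma}

\begin{proof}
Choose $m$ larger than the number of elements of $\Gamma$ which can move a given point of $X$ by at most $4\kappa+4R$, and put $K=m+1$. After inverting $g$ or $h$ if necessary, both translate in the direction of the parametrization. Let $t_0$ be the left end of the interval. By (b), each commutator $g^{-i}h^{-1}g^ih$ with $1\leq i\leq m$ moves $L_g(t_0)$ by at most $4\kappa+4R$. So two of these commutators coincide. Then $h$ commutes with a nontrivial power of $g$, and hence with $g$.
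\end{proof}

\begin{proposition}\label{prop:hyp}
A torsion-free hyperbolic group $\Gamma$ is $n$-admissible for all sufficiently large $n$.
\end{proposition}

\begin{proof}
A subgroup with nontrivial centre is infinite cyclic, which gives (A2). Suppose that (A1) fails for infinitely many $n$, with solutions $x_n,y_n,z_n$. If two of these three elements commuted, they would lie in a maximal cyclic subgroup containing a power of the third, and so the third itself. Thus no two of them commute.

Put $a_n=x_n^n$, $b_n=y_n^n$ and $c_n=z_n^{n+1}$, so that $a_nb_nc_n=1$. We will use only that the exponents are at least $n$, so the three elements may be permuted cyclically. Choose a vertex $o_n$ minimizing
$$
\lambda_n=\max\{d(o_n,a_no_n),\,d(o_n,b_no_n),\,d(o_n,c_no_n)\}.
$$
By (a) we have $\lambda_n\geq n\varepsilon$ and
\begin{equation}\label{eq:short}
\ell(x_n),\ \ell(y_n),\ \ell(z_n)\leq\lambda_n/n .
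\end{equation}
An ultralimit of the pointed spaces $(X,d/\lambda_n,o_n)$ is an $\R$-tree $T$. It carries limit isometries $a,b,c$ with $abc=1$ and, by the choice of $o_n$, without a common fixed point. By (b) and (c), the lines $L_{x_n},L_{y_n},L_{z_n}$ converge to lines $A,B,C\subset T$, and these are the characteristic sets of $a,b,c$: the axis for a hyperbolic isometry, and the fixed set for an elliptic one. If $a$, $b$ and $ab$ were all elliptic, they would have a common fixed point. So we may assume that $c=(ab)^{-1}$ is hyperbolic.

We claim that $C$ shares a nondegenerate segment with one of $A$, $aB$, $aC$. Suppose first that there is a point $o\in A\cap B$. The segment $[o,abo]$ contains a nondegenerate segment of $C$, and it lies in $[o,ao]\cup a[o,bo]\subset A\cup aB$. Suppose next that $A\cap B=\varnothing$, and let $J$ be the bridge between $A$ and $B$. Then the axis of $ab$ contains both $J$ and $aJ$ (see \cite[\S1]{CM}), so $aJ\subset C\cap aC$. This proves the claim.

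Since quadrilaterals in $X$ are thin, for infinitely many $n$ the line $L_{z_n}$ stays within a fixed distance of one of $L_{x_n}$, $a_nL_{y_n}$, $a_nL_{z_n}$ along a length at least a fixed positive multiple of $\lambda_n$. By \eqref{eq:short} and Lemma \ref{lem:period}, for some $n$ the element $z_n$ commutes with one of
$$
x_n,\qquad a_ny_na_n^{-1},\qquad a_nz_na_n^{-1}.
$$
In the second case $z_n$ commutes with $a_n$, because $c_n^{-1}=(a_nb_na_n^{-1})a_n$. In the third case it does so by malnormality. Hence in all cases $z_n$ commutes with $x_n$, a contradiction.
\end{proof}

\subsection{The manifolds $Y_n$}

Let $P$ be a pair of pants and let $n\geq2$. Glue three solid tori to $P\times[0,1]$ along the three annuli of $\partial P\times[0,1]$, so that the annuli wind $n$, $n$ and $n+1$ times around the cores of the solid tori. Call the resulting $3$-manifold $Y_n$. By the Seifert--van Kampen theorem
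$$
\pi_1(Y_n)=\langle x,y,z\mid x^ny^nz^{n+1}\rangle .
$$
So every homomorphism from $\pi_1(Y_n)$ to an $n$-admissible group has abelian image.

\begin{lemma}\label{lem:Y}
Let $Y=Y_n$ and let $V$ be a handlebody of genus two.
\begin{enumerate}[(1)]
\item The map $H_1(\partial Y)\to H_1(Y)$ is onto, and there is a homeomorphism $h\colon\partial V\to\partial Y$ taking $\ker(H_1(\partial V)\to H_1(V))$ onto $\ker(H_1(\partial Y)\to H_1(Y))$.
\item $Y$ is irreducible, has incompressible boundary, and contains no incompressible torus.
\end{enumerate}
\end{lemma}

\begin{proof}
The boundary of $Y$ consists of two copies of $P$ joined by three annuli, so it is connected of genus two. We have $H_1(Y)\cong\Z^2$ and $\chi(Y)=-1$, so $H_2(Y)=0$ and $H_1(Y,\partial Y)\cong H^2(Y)=0$. Thus $H_1(\partial Y)\to H_1(Y)$ is onto, and its kernel is a Lagrangian direct summand. The mapping class group acts transitively on such summands, which gives $h$.

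The manifold $Y$ is a union of handlebodies along incompressible annuli, so it is irreducible. A compressing disc for $\partial Y$ would split $\pi_1(Y)$ as a free product of two groups with positive first Betti numbers. Then $\pi_1(Y)$ would map onto $F_2$, contrary to Proposition \ref{prop:raag}.

Finally, isotope an incompressible torus to meet the gluing annuli minimally. If it meets them, then one of its pieces is an incompressible annulus in $P\times[0,1]$ with boundary in $\partial P\times[0,1]$. Since the peripheral subgroups of $\pi_1(P)$ form a malnormal family, this annulus is parallel into $\partial P\times[0,1]$, which contradicts minimality. So the torus lies in a handlebody, and this is impossible.
\end{proof}

\section{Realization of groups by hyperbolic $3$-manifolds}\label{sec:real}

In this section $G$ is a finitely presented group and $\xi\in H_3(G)$.

\subsection{Prescribing the fundamental class}

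\begin{lemma}\label{lem:N}
There are a closed oriented $3$-manifold $N$ and a map $f\colon N\to BG$ such that $f_\#$ is onto, $f_*[N]=\xi$ and $b_1(N)=b_1(G)$.
\end{lemma}

\begin{proof}
Every three-dimensional homology class is represented by a map of a closed oriented, possibly disconnected, $3$-manifold. Take the connected sum of its components and of one copy of $S^1\times S^2$ for each generator of $G$, mapped through $S^1$ onto this generator. We get $f\colon N\to BG$ with $f_\#$ onto and $f_*[N]=\xi$.

The kernel of $f_\#$ is the normal closure of finitely many elements, and their homology classes generate the kernel of $H_1(N)\to H_1(G)$. If $b_1(N)>b_1(G)$, then one of these classes has infinite order. Represent the corresponding element by a knot and perform an integral surgery on it. The map $f$ extends over the trace of the surgery, so the new manifold still represents $\xi$. The new map is still onto on fundamental groups, because the group of the knot exterior maps onto $\pi_1(N)$. The knot meets some closed surface with nonzero algebraic intersection number, so its meridian is rationally null-homologous in the exterior. Therefore the surgery lowers $b_1$ by one, and we finish by induction.
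\end{proof}

\subsection{The realization theorem}

We need the following special case of a theorem of Myers.

\begin{theorem}[Myers {\cite[Theorem 1.1]{Myers}}]\label{thm:myers}
Let $W$ be a $3$-manifold and let $J$ be a non-empty finite union of disjoint properly embedded arcs which meets every sphere component of $\partial W$ in at least two points. Then $J$ is homotopic rel endpoints to a union of disjoint arcs whose exterior $E$ is irreducible, has incompressible boundary, and is such that every properly embedded incompressible annulus or torus in $E$ is boundary-parallel.
\end{theorem}

\begin{theorem}\label{thm:main}
Let $G$ be a finitely presented group, $\xi\in H_3(G)$ and $n\geq2$. There are a closed oriented hyperbolic $3$-manifold $M$ and an epimorphism $e\colon\pi_1(M)\to G$ such that $e_*[M]=\xi$ and every homomorphism from $\pi_1(M)$ to an $n$-admissible group factors through $e$. In particular $b_1(M)=b_1(G)$.
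\end{theorem}

\begin{proof}
\emph{Step 1: the manifold.} Take $f\colon N\to BG$ from Lemma \ref{lem:N}. Let $k_1,\dots,k_s$ normally generate $\ker f_\#$ and let $g_1,\dots,g_t$ generate $\pi_1(N)$, where $s,t\geq1$ and trivial elements are allowed. Choose disjoint balls $B_{ij}\subset N$, one for each pair $(i,j)$, each joined to the basepoint by a path. In the complement of their interiors choose disjoint arcs, two for each ball and with ends on its boundary, such that the two arcs at $B_{ij}$ represent $k_i$ and $g_j$. After a homotopy of the arcs we may assume that their exterior $E$ is as in Theorem \ref{thm:myers}.

The ball $B_{ij}$ together with neighbourhoods of its two arcs is a genus two handlebody $V_{ij}$, and the image of $\pi_1(V_{ij})$ in $\pi_1(N)$ is conjugate to $\langle k_i,g_j\rangle$. We have $N=E\cup\bigcup V_{ij}$. Define
$$
M=E\cup\bigcup_{i,j}Y_{ij},
$$
where $Y_{ij}$ is a copy of $Y_n$ glued in place of $V_{ij}$ by the homeomorphism $h$ of Lemma \ref{lem:Y}. Orient $M$ so that its orientation agrees with that of $N$ on $E$.

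\emph{Step 2: hyperbolicity.} The manifold $M$ is a union of irreducible pieces along the incompressible surface $\partial E$, so it is Haken. Isotope an incompressible torus to meet $\partial E$ minimally. If it meets $\partial E$, then one of its pieces is an incompressible annulus in $E$. This annulus is boundary-parallel, which contradicts minimality. So the torus lies in $E$ or in some $Y_{ij}$. The first is impossible because $\partial E$ has no torus components, and the second by Lemma \ref{lem:Y}. If $M$ were Seifert fibred, then $\partial E$ would be isotopic to a horizontal surface, and $E$ would be an interval bundle and contain an essential annulus. Hence $M$ is hyperbolic by Thurston's theorem \cite{Thurston}.

\emph{Step 3: the epimorphism.} Fix $(i,j)$ and write $V=V_{ij}$, $Y=Y_{ij}$. Since $f_\#(k_i)=1$, the homomorphism $\pi_1(V)\to G$ factors through $\Z$. So after a homotopy of $f$ we have $f|_V=\gamma\circ u$ for some maps $u\colon V\to S^1$ and $\gamma\colon S^1\to BG$. The class of $u|_{\partial V}$ in $H^1(\partial V)$ vanishes on $\ker(H_1(\partial V)\to H_1(V))$. By Lemma \ref{lem:Y} it comes from $H^1(Y)$, so $u|_{\partial V}$ extends to a map $u'\colon Y\to S^1$. Define $f'\colon M\to BG$ to be $f$ on $E$ and $\gamma\circ u'$ on each $Y$, and put $e=f'_\#$.

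The homomorphism $e$ is onto because $\pi_1(E)\to\pi_1(N)$ is onto. The difference $f'_*[M]-f_*[N]$ is the sum of the classes of the closed manifolds $Y\cup(-V)$, each of which maps to $BG$ through a circle. These classes vanish, so $e_*[M]=\xi$.

\emph{Step 4: factorization.} Let $\rho\colon\pi_1(M)\to\Lambda$ be a homomorphism to an $n$-admissible group. By (A1) its restriction to each $\pi_1(Y_{ij})$ has abelian image. The meridians of $V_{ij}$ are null-homologous in $Y_{ij}$, so $\rho$ kills them. Therefore the restriction of $\rho$ to $\pi_1(E)$ descends to a homomorphism
$$
\sigma\colon\pi_1(N)\to\Lambda .
$$
The group $\pi_1(\partial V_{ij})$ maps onto $\pi_1(V_{ij})$ and has abelian image under $\rho$. Hence $\sigma(k_i)$ commutes with $\sigma(g_j)$ for all $i$ and $j$, that is, each $\sigma(k_i)$ is central in $\sigma(\pi_1(N))$.

If $\sigma(k_i)\neq1$, then (A2) gives a homomorphism $\pi_1(N)\to\R$ which does not vanish on $k_i$. But every homomorphism $\pi_1(N)\to\R$ factors through $f_\#$, since $f_\#$ is onto and $b_1(N)=b_1(G)$. So all $\sigma(k_i)$ are trivial, and $\sigma=\tau\circ f_\#$ for some $\tau\colon G\to\Lambda$.

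The homomorphisms $\rho$ and $\tau\circ e$ agree on $\pi_1(E)$. On $\pi_1(Y_{ij})$ both have abelian image, so both factor through $H_1(Y_{ij})$. They agree on $\pi_1(\partial Y_{ij})$, which maps onto $H_1(Y_{ij})$, so they agree on $\pi_1(Y_{ij})$. Each $Y_{ij}$ is attached to $E$ along a connected surface, so these subgroups together with $\pi_1(E)$ generate $\pi_1(M)$. Thus $\rho=\tau\circ e$. The case $\Lambda=\Z$ gives $b_1(M)=b_1(G)$.
\end{proof}

\begin{proposition}\label{prop:effective}
There is an algorithm which outputs a triangulation of a manifold $M$ as in Theorem \ref{thm:main}. Its input is $n$, a finite presentation of $G$, and a representative of $\xi$, given as a finite list of triangulated closed oriented $3$-manifolds with homomorphisms from their fundamental groups to $G$.
\end{proposition}

\begin{proof}
In the proof of Lemma \ref{lem:N} we know at each stage words for the images of generators of $\pi_1(N)$, and loops mapping to the generators of $G$. Write $\tilde w$ for the word $w$ evaluated on these loops. Then $\ker f_\#$ is normally generated by the elements $\tilde R$, for the relators $R$ of $G$, and by the elements $g\,\tilde w_g^{-1}$, where $g$ is a generator of $\pi_1(N)$ with image word $w_g$. Homology is computable, so $N$ and the elements $k_i$, $g_j$ can be computed.

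The only remaining non-explicit step is the use of Theorem \ref{thm:myers}, which enters only in Step 2. Enumerate all systems of disjoint simplicial arcs in iterated subdivisions, together with simplicial homotopies to the initial system. For each of them build $M$ and test whether it is hyperbolic, which is decidable \cite{Manning,Kuperberg}. By Step 2 the search ends, and Steps 3 and 4 apply to its result.
\end{proof}

\subsection{Systems of hypersurfaces and mapping degrees}

Following \cite{MM}, let $\mathcal H^{fr}_r(M)$ be the set of framed cobordism classes of systems of $r$ disjoint connected framed hypersurfaces in $M$ with connected complement. The Pontryagin--Thom construction identifies it with the set $\epi(\pi_1(M),F_r)$ of epimorphisms \cite[Proposition 2.4 and Theorem 2.10]{MM}.

\begin{corollary}\label{cor:systems}
For every finitely generated group $G$ there are a closed hyperbolic $3$-manifold $M$ and an epimorphism $\pi_1(M)\to G$ which induces, for all $r$, bijections
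$$
\Hom(G,F_r)\cong\Hom(\pi_1(M),F_r)\qquad\text{and}\qquad \epi(G,F_r)\cong\mathcal H^{fr}_r(M).
$$
The groups $\pi_1(M)$ and $G$ have the same corank, the same limit quotients and the same largest residually free quotient.
\end{corollary}

\begin{proof}
By Guba's theorem \cite{Guba} there is a finitely presented group $G_0$ mapping onto $G$ such that every homomorphism from $G_0$ to a free group factors through $G$. Apply Theorem \ref{thm:main} and Proposition \ref{prop:raag} to $G_0$. The last sentence follows because a homomorphism to a residually free group factors through $G$ as well.
\end{proof}

\begin{example}
The group $\operatorname{Out}(\pi_1(M))$ is finite by Mostow rigidity. So the number of epimorphisms $\pi_1(M)\to F_r$ up to $\aut(\pi_1(M))\times\aut(F_r)$ is finite if and only if $G$ has finitely many normal subgroups with quotient $F_r$. Both cases occur for every $r\geq2$: the direct power $G=(F_r)^k$ has exactly $k$ such subgroups, and $G=F_{r+1}$ has infinitely many. For $G=\Z^k$ and arbitrary $\xi\in H_3(\Z^k)=\bigwedge^3\Z^k$, Theorem \ref{thm:main} gives hyperbolic manifolds of corank one with any prescribed triple cup product form.
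\end{example}

Let $D(M,N)$ be the set of degrees of all maps $M\to N$. It contains $0$. If $N$ is hyperbolic, it is finite, as one sees from the simplicial volume. If $N$ has an orientation-reversing isometry, it is symmetric. There are no further restrictions.

\begin{corollary}\label{cor:degrees}
Let $N$ be a closed oriented hyperbolic $3$-manifold and let $A\subset\Z$ be a finite set containing $0$. If $N$ has an orientation-reversing isometry, assume that $A=-A$. Then $A=D(M,N)$ for some closed oriented hyperbolic $3$-manifold $M$.
\end{corollary}

\begin{proof}
Let $\Gamma=\pi_1(N)$ and $A\setminus\{0\}=\{a_1,\dots,a_k\}$. Put $G=\Gamma^k$ and $\xi=\sum_i a_i(\iota_i)_*[N]$, where $\iota_i$ is the inclusion of the $i$-th factor. Take $M$ from Theorem \ref{thm:main}, with $n$ so large that $\Gamma$ is $n$-admissible. Since $N$ is aspherical, $D(M,N)$ is the set of values $\tau_*\xi\in H_3(\Gamma)=\Z$ for $\tau\colon G\to\Gamma$.

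If $\tau$ is nontrivial on two factors, then its image is cyclic and $\tau_*\xi=0$. Otherwise $\tau$ is the projection onto some $i$-th factor followed by an endomorphism of $\Gamma$, and $\tau_*\xi$ is $a_i$ times the degree of a self-map of $N$. Such a degree is $0$ or $\pm1$. By the Hopf property and Mostow rigidity, $-1$ occurs only if $N$ has an orientation-reversing isometry. So $D(M,N)\subset A$, and the projections and the trivial homomorphism give equality.
\end{proof}

\section{Undecidable problems for hyperbolic $3$-manifolds}\label{sec:undec}

In this section the input of an algorithm is a triangulation of a closed oriented $3$-manifold which is known to be hyperbolic.

\subsection{Pairs of epimorphisms onto free groups}

Let $r\geq2$ and let $Q=\langle a_1,\dots,a_r\mid R_1,\dots,R_m\rangle$ be a finite presentation. Define a group $G_Q$ with generators $a_1,\dots,a_r,u_1,\dots,u_m$ and relations
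$$
[u_i,v_j]=1,\qquad [a_ku_ia_k^{-1},v_j]=1\qquad\text{for all } i,j,k,
$$
where $v_j=u_j^{-1}R_j$. Killing all $u_i$, or all $v_j$, leaves the free group on $a_1,\dots,a_r$. Denote the two quotient maps by $\varphi_1,\varphi_2\colon G_Q\to F_r$. Thus $\varphi_1(u_j)=1$ and $\varphi_2(u_j)=R_j$.

\begin{lemma}\label{lem:two}
The group $G_Q$ maps onto $F_r\times F_r$ if and only if $Q$ presents the trivial group.
\end{lemma}

\begin{proof}
Let $\rho\colon G_Q\to F_r$ be a homomorphism with $\rho(u_i)\neq1$ and $\rho(v_j)\neq1$ for some $i,j$. The centralizer $Z$ of $\rho(v_j)$ is cyclic. It contains all $\rho(u_l)$ and all $\rho(a_ku_ia_k^{-1})$, and by malnormality it contains all $\rho(a_k)$. So $\rho$ has cyclic image.

Hence every epimorphism $G_Q\to F_r$ factors through $\varphi_1$ or $\varphi_2$. Since $F_r$ is Hopfian, it differs from one of them by an automorphism of $F_r$. The two coordinates of an epimorphism onto $F_r\times F_r$ have different kernels. So such an epimorphism exists if and only if $(\varphi_1,\varphi_2)$ is onto. The image of $(\varphi_1,\varphi_2)$ is generated by the pairs $(a_k,a_k)$ and $(1,R_j)$. It is Mihailova's subgroup, consisting of the pairs of words which are equal in the group presented by $Q$, and it is everything exactly when that group is trivial.
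\end{proof}

\begin{theorem}\label{thm:product}
Fix $r\geq2$. No algorithm decides whether the fundamental group of a closed hyperbolic $3$-manifold admits an epimorphism onto $F_r\times F_r$.
\end{theorem}

\begin{proof}
No algorithm decides whether a finite presentation with two generators defines the trivial group (\cite[\S3]{Miller}, see also \cite[Theorem 3.4]{Tsouvalas}). Adding generators, and relators killing them, we get the same for $r$ generators. Given $Q$, use Proposition \ref{prop:effective} with $G=G_Q$, $\xi=0$ and $n=2$ to construct $M$. Both coordinates of a homomorphism $\pi_1(M)\to F_r\times F_r$ factor through $G_Q$. By Lemma \ref{lem:two}, an epimorphism exists if and only if $Q$ presents the trivial group.
\end{proof}

\begin{remark}
For these manifolds the epimorphisms onto $F_r$ are completely known: up to $\aut(F_r)$ they are $\varphi_1\circ e$ and $\varphi_2\circ e$. Only their relative position is undecidable.
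\end{remark}

\subsection{Degree one maps}

Let $\gamma_3(\pi)=[[\pi,\pi],\pi]$. The integer Heisenberg group $\Heis=F_2/\gamma_3(F_2)$ is a lattice in the real Heisenberg group, and the quotient is a closed aspherical $3$-manifold $\Nil$, the \emph{Heisenberg nilmanifold}. Fix an orientation of it. The group $\Heis$ fails (A2), so we need a substitute for the factorization in Theorem \ref{thm:main}.

\begin{lemma}\label{lem:nil}
Let $G=F_k/\gamma_3(F_k)$ and let $e\colon\pi\to G$ be an epimorphism from a finitely generated group with $b_1(\pi)=k$. Then every homomorphism $\pi\to\Heis$ factors through $e$.
\end{lemma}

\begin{proof}
The group $G$ is free among nilpotent groups of class two, so the induced epimorphism $\pi/\gamma_3(\pi)\to G$ has a section. The image $S$ of the section maps onto a finite index subgroup of $H_1(\pi)$, so $S$ has finite index in the finitely generated nilpotent group $\pi/\gamma_3(\pi)$. The kernel of $\pi/\gamma_3(\pi)\to G$ meets $S$ trivially, so it is finite. A homomorphism $\pi\to\Heis$ kills $\gamma_3(\pi)$, and it kills this finite group because $\Heis$ is torsion-free.
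\end{proof}

Any two elements $u,v\in G=F_k/\gamma_3(F_k)$ define a homomorphism $\Heis\to G$ sending the two generators to $u$ and $v$. Let $\xi(u,v)\in H_3(G)$ be the image of $[\Nil]$. For $\tau\colon G\to\Heis$ write $\bar\tau\colon G\to\Z^2$ for its composition with the abelianization.

\begin{lemma}\label{lem:deg}
$\tau_*\xi(u,v)=\det(\bar\tau u,\bar\tau v)^2\,[\Nil]$.
\end{lemma}

\begin{proof}
The composite $\Heis\to G\to\Heis$ extends to an endomorphism of the real Heisenberg group. It has determinant $d=\det(\bar\tau u,\bar\tau v)$ on the abelianization and acts on the centre as multiplication by $d$. So the induced self-map of $\Nil$ multiplies the invariant volume form by $d^2$.
\end{proof}

\begin{theorem}\label{thm:degree}
No algorithm decides whether a closed oriented hyperbolic $3$-manifold admits a map of degree one onto $\Nil$. The same holds for degree $\pm1$.
\end{theorem}

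\begin{proof}
By the negative solution of Hilbert's tenth problem \cite{Mat}, no algorithm decides whether a finite system $\mathcal S$ of equations of the forms
$$
x_i=1,\qquad x_i+x_j=x_l,\qquad x_ix_j=x_l
$$
in unknowns $x_1,\dots,x_m$ has an integer solution. Given $\mathcal S$, let $G$ be the free nilpotent group of class two with basis $\alpha,\beta,s_1,\dots,s_m,t_1,\dots,t_m$. Let $\mathcal P$ be the following list of pairs of elements of $G$:
\begin{itemize}
\item $(s_i,\alpha)$, $(t_i,\beta)$ and $(s_it_i,\alpha\beta)$ for each $i$;
\item $(s_i\alpha^{-1},\beta)$ for each equation $x_i=1$;
\item $(s_is_js_l^{-1},\beta)$ for each equation $x_i+x_j=x_l$;
\item $(\alpha t_i,s_jt_l)$ for each equation $x_ix_j=x_l$.
\end{itemize}
Put
$$
\xi=\xi(\alpha,\beta)+2\sum_{(u,v)\in\mathcal P}\xi(u,v).
$$
This class is given by an explicit list of maps of $\Nil$, so Proposition \ref{prop:effective} constructs a hyperbolic manifold $M$ with an epimorphism $e\colon\pi_1(M)\to G$ such that $e_*[M]=\xi$ and $b_1(M)=b_1(G)$. Since $\Nil$ is aspherical, Lemmas \ref{lem:nil} and \ref{lem:deg} show that $D(M,\Nil)$ is the set of values
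$$
\det(\bar\tau\alpha,\bar\tau\beta)^2+2\sum_{(u,v)\in\mathcal P}\det(\bar\tau u,\bar\tau v)^2 .
$$
Here $\bar\tau$ runs over all homomorphisms $G\to\Z^2$, since each of them lifts to $\Heis$.

Such a value is never negative. It equals $1$ exactly when $\bar\tau\alpha,\bar\tau\beta$ is a basis of $\Z^2$ and all determinants in the sum vanish. Use this basis as coordinates. The pairs of the first kind say that $\bar\tau s_i=(x_i,0)$ and $\bar\tau t_i=(0,x_i)$ for some integers $x_i$. The determinants of the remaining pairs are then
$$
x_i-1,\qquad x_i+x_j-x_l,\qquad x_l-x_ix_j .
$$
So $1\in D(M,\Nil)$ if and only if $\mathcal S$ has an integer solution.
\end{proof}

\begin{corollary}
Fix a triangulation of $\Nil$. There is no computable function $b$ such that every closed hyperbolic $3$-manifold with $t$ tetrahedra which has a degree one map onto $\Nil$ has one which is simplicial after at most $b(t)$ barycentric subdivisions of the domain.
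\end{corollary}

\begin{proof}
Otherwise a finite search would solve the problem of Theorem \ref{thm:degree}.
\end{proof}

\section{Final remarks}

Theorem \ref{thm:main} shows that no description of the sets $\mathcal H^{fr}_r(M)$ valid for all hyperbolic $3$-manifolds can be simpler than the Makanin--Razborov description for arbitrary groups. Several questions are not settled by it.

\medskip
1. The manifold $M$ has to depend on the hyperbolic target, because the identity map of the torsion-free hyperbolic group $\pi_1(M)$ factors through $e$ only if $e$ is an isomorphism. For which other classes of targets, for instance groups with torsion, is there a similar theorem?

\medskip
2. Theorem \ref{thm:degree} concerns maps of degree one, and the target in Theorem \ref{thm:product} is not a $3$-manifold group. Can one decide, for two closed $3$-manifolds, whether there is a map of nonzero degree between them, or an epimorphism between their fundamental groups?

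\medskip
3. We have no control over the genera of the surfaces which represent a given epimorphism in our manifolds. In particular, our results say nothing about the question in \cite[Section 5]{MM} on Reeb epimorphisms whose level surfaces have prescribed genera. Which parts of $\epi(G,F_r)$ can be represented by surfaces of small genus?

\end{document}
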